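\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NC}{N^{\mathbb{C}}}
\newcommand{\NR}{N^{\mathbb{R}}}

\title{Complex equiangular lines, Hadamard products,\\ and eigenvalue multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\NC_\alpha(r)$ be the maximum number of \emph{equiangular lines} in $\CC^r$ with common angle $\arccos\alpha$. In 1973, Lemmens and Seidel posed the problem of finding the real analogue of this number, and Jiang, Tidor, Yao, Zhang, and Zhao solved it for fixed $\alpha$ in high dimensions. We settle the asymptotics of the complex problem for every $\alpha\in(0,1)$ by proving that
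$$\lim_{r\to\infty}\frac{\NC_\alpha(r)}{r}=\begin{cases}2&\mbox{if }\frac12<\alpha<1,\\[2pt]
3&\mbox{if }\frac13<\alpha\leq\frac12,\\[2pt]
\frac{2k}{k-1}&\mbox{if }0<\alpha\leq\frac13,\mbox{ where }k=\left\lceil\frac{1+\alpha}{2\alpha}\right\rceil.\end{cases}$$
The previous upper bound, due to Balla, was $1+1/\alpha$. For $\alpha\geq 1/2$ and large $r$ we also find the exact value, which is $2r-1$ if $\alpha>1/2$, and $3r-3$ if $\alpha=1/2$.

The upper bounds start from Hadamard products of positive semidefinite matrices, following the approach of R\"aty, Sudakov, and Tomon to positive discrepancy. This reduces the problem to a bound on eigenvalue multiplicities in graphs with arbitrarily small edge weights, which we also prove.
\end{abstract}

\section{Introduction}

Equiangular lines are studied in discrete geometry, algebraic combinatorics, frame theory, and quantum information. A family of lines through the origin, spanned by unit vectors $v_1,\dots,v_n$, is \emph{equiangular} with angle $\arccos\alpha$ if
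$$|\langle v_a,v_b\rangle|=\alpha\qquad\mbox{for all }a\neq b.$$
For $\alpha\in(0,1)$, let $\NR_\alpha(r)$ and $\NC_\alpha(r)$ be the largest size of such a family in $\RR^r$ and $\CC^r$, respectively. We are interested in the case where $\alpha$ is fixed and $r$ is large.

In 1973, Lemmens and Seidel \cite{LS73} asked for the value of $\NR_\alpha(r)$, and proved that $\NR_{1/3}(r)=2r-2$ for large $r$. Neumaier \cite{Neumaier} treated $\alpha=1/5$, and much later Bukh \cite{Bukh} showed that $\NR_\alpha(r)=O_\alpha(r)$ for every $\alpha$. Balla, Dr\"axler, Keevash, and Sudakov \cite{BDKS} proved that no fixed angle allows more than $2r-2$ lines in high dimensions. After further progress by Jiang and Polyanskii \cite{JP}, the problem was solved by Jiang, Tidor, Yao, Zhang, and Zhao \cite{JTYZZ}. If $k$ is the least order of a graph with spectral radius exactly $\frac{1-\alpha}{2\alpha}$, then for large $r$,
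$$\NR_\alpha(r)=\left\lfloor\frac{k(r-1)}{k-1}\right\rfloor,$$
and if there is no such graph, then $\NR_\alpha(r)=r+o(r)$. See Balla and Buci\'c \cite{BB} for quantitative improvements.

Much less was known in $\CC^r$. Delsarte, Goethals, and Seidel \cite{DGS} proved that $\NC_\alpha(r)\leq r^2$, and Zauner \cite{Zauner} conjectured that equality holds for $\alpha=1/\sqrt{r+1}$. For fixed $\alpha$, the real arguments rely on the graph given by the signs of the inner products, whereas a complex inner product may lie anywhere on a circle. Using projections of matrices, Balla \cite{Balla} nevertheless obtained the linear bound
\begin{equation}\label{equ:balla}
\NC_\alpha(r)\leq\left(1+\frac1\alpha+o(1)\right)r.
\end{equation}
To the best of our knowledge, this has remained the strongest upper bound. It leaves open the complex version of the problem of Lemmens and Seidel.

\begin{problem}\label{prob:main}
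For each $\alpha\in(0,1)$, decide whether $\lim_{r\to\infty}\NC_\alpha(r)/r$ exists, and find its value.
\end{problem}

\subsection{Our results}

We solve Problem \ref{prob:main} for every angle.

\begin{theorem}\label{thm:main}
For every $\alpha\in(0,1)$,
$$\lim_{r\to\infty}\frac{\NC_\alpha(r)}{r}=\begin{cases}2&\mbox{if }\frac12<\alpha<1,\\[2pt]
3&\mbox{if }\frac13<\alpha\leq\frac12,\\[2pt]
\frac{2k}{k-1}&\mbox{if }0<\alpha\leq\frac13,\mbox{ where }k=\left\lceil\frac{1+\alpha}{2\alpha}\right\rceil.\end{cases}$$
\end{theorem}

In particular, every fixed angle allows at most $(4+o(1))r$ lines, and the constant $4$ is attained only at $\alpha=1/3$. The theorem improves (\ref{equ:balla}) for all $\alpha$ other than $1/2$ and $1/3$, and shows that (\ref{equ:balla}) is tight at these two values. If $1/\alpha$ is an odd integer, then the complex limit is twice the real one. In general, however, the two behave differently. The real limit equals $1$ outside a countable set of algebraic numbers, while the complex limit is a step function. For angles of at most $\pi/3$, we can remove the error term.

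\begin{theorem}\label{thm:exact}
Let $\alpha\in[1/2,1)$, and let $r$ be sufficiently large with respect to $\alpha$. Then
$$\NC_\alpha(r)=\begin{cases}2r-1&\mbox{if }\alpha>1/2,\\ 3r-3&\mbox{if }\alpha=1/2.\end{cases}$$
\end{theorem}

Our upper bounds build on an idea of R\"aty, Sudakov, and Tomon \cite{RST}. They encode a one-sided eigenvalue bound as a positive semidefinite matrix, and take its Hadamard product with a second such matrix coming from the spectral decomposition, treating the top eigenvector separately. The product is positive semidefinite and can also be evaluated entry by entry, which gives control of the other end of the spectrum. Related arguments appear in \cite{Balla,Ihringer}, and the method is developed further in \cite{JMTZ}. We apply it to the Gram matrix of the lines and its complex conjugate, whose Hadamard product does not depend on the unknown phases. The resulting bound on the second eigenvalue is close to what Balla \cite{Balla} derives by projections, and it recovers (\ref{equ:balla}).

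The new step is to use this information to study the \emph{real part} of the Gram matrix. We show that it defines a graph with nonnegative edge weights and bounded weighted degrees, which has an eigenvalue of multiplicity at least $n-2r$.

\subsection{Eigenvalue multiplicities}

The main ingredient of \cite{JTYZZ} is that the second eigenvalue of a connected graph of bounded degree has sublinear multiplicity. Our weighted graphs may be complete, with most weights of order $1/n$, so that result does not apply. We prove the following substitute.

\begin{theorem}\label{thm:mult}
Let $k\geq2$ be an integer, and let $\theta,w_0,C>0$ satisfy $(k-2)w_0<\theta$. Let $W$ be a symmetric $n\times n$ matrix with zero diagonal, entries in $[0,w_0]$, and row sums at most $C$. Suppose that
\begin{equation}\label{equ:local}
x^TWx\leq\theta\|x\|_2^2+\frac Cn\|x\|_1^2\qquad\mbox{for every }x\in\RR^n.
\end{equation}
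Then the multiplicity of $\theta$ as an eigenvalue of $W$ is at most
$$\frac nk+O\left(\frac{n}{(\log n)^{1/(4k-3)}}\right),$$
where the implied constant depends only on $k,\theta,w_0,C$.
\end{theorem}

The main term is attained by a disjoint union of $k$-vertex cliques with edge weights $\theta/(k-1)$. From \cite{JTYZZ} we borrow the idea of removing a net of vertices. In place of counting closed walks, we then use a pointwise inequality for eigenvectors.

\subsection{Lower bounds}

The extremal real configurations consist of many copies of a block of $k$ lines, each copy saving one dimension. Over $\CC$, two further things are possible. First, the phases inside a block can be varied continuously, so one value of $k$ serves a whole interval of angles. Second, the inner products between different blocks can be rotated by angles of order $r^{-1/2}$ so that the rank drops by about half.

To arrange the latter exactly, we join the blocks using rows of a Hadamard matrix. This use of Hadamard matrices is modelled on the Steiner equiangular tight frames of \cite{GS70,FMT}. For $\alpha>1/2$, we use a circulant Gram matrix which has one zero eigenvalue in each pair of opposite nonzero frequencies, as do the frames of Renes \cite{Renes} built from Paley tournaments. A fixed point argument provides such a matrix in every large dimension.

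\medskip
\noindent
\textbf{Organization.} Section \ref{sect:prelim} contains notation and standard facts. In Section \ref{sect:gram}, we analyse the Gram matrix using Hadamard products. We prove Theorem \ref{thm:exact} in Section \ref{sect:small}, and Theorem \ref{thm:mult} in Section \ref{sect:mult}. In Section \ref{sect:large}, we give the main construction and complete the proof of Theorem \ref{thm:main}. The last section lists some remaining questions.

\section{Preliminaries}\label{sect:prelim}

\subsection{Matrix notation}

We write $I$, $J$ and $\one$ for the identity matrix, the all-one matrix and the all-one vector, with a subscript for the size when needed. The letter $i$ is reserved for the imaginary unit. For a matrix $A$, its entrywise conjugate is $\overline A$, its conjugate transpose is $A^*$, and $\re A=(A+\overline A)/2$. Its operator norm is $\|A\|$ and its Frobenius norm is $\|A\|_F$. The symbols $\circ$ and $\otimes$ stand for the Hadamard (entrywise) product and the Kronecker product.

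For Hermitian matrices, $A\succeq B$ means that $A-B$ is positive semidefinite. Entrywise conjugation preserves this order, and it also preserves rank. We use the following standard form of Schur's theorem.

\begin{lemma}[Schur product theorem]\label{lemma:schur}
If $A\succeq A'\succeq0$ and $B\succeq B'\succeq0$, then $A\circ B\succeq A'\circ B'\succeq 0$.
\end{lemma}

\subsection{Gram matrices}

From now on, $\alpha\in(0,1)$ is fixed, and
$$\lambda=\frac1\alpha-1,\qquad c=\lambda(\lambda+2).$$
Outside Section \ref{sect:mult}, implied constants depend only on $\alpha$. Call a Hermitian matrix $G$ \emph{admissible} if $G\succeq0$, its diagonal entries equal $\lambda+1$, and all its other entries have absolute value $1$. These are exactly the Gram matrices of equiangular unit vectors, divided by $\alpha$. Hence, $\NC_\alpha(r)$ is the largest size of an admissible matrix of rank at most $r$. The matrix $\lambda I_r+J_r$ shows that $\NC_\alpha(r)\geq r$. Every admissible $G$ satisfies
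\begin{equation}\label{equ:identity}
G\circ\overline G=cI+J.
\end{equation}
Conjugating $G$ by a diagonal unitary matrix preserves admissibility and rank.

\subsection{Circulant matrices}

Let $\omega=e^{2\pi i/q}$, where the positive integer $q$ will be clear from the context. For $f:\ZZ_q\to\CC$, let $\widehat f(j)=\sum_a f(a)\omega^{ja}$. The transform of the convolution $(f*f')(a)=\sum_bf(b)f'(a-b)$ is the product of the transforms. The vectors $\chi_j=q^{-1/2}(\omega^{ja})_{a\in\ZZ_q}$ form an orthonormal basis of $\CC^q$. A change of the summation variable gives the following.

\begin{claim}\label{claim:circulant}
The matrix $(f(b-a))_{a,b}$ maps $\chi_j$ to $\widehat f(j)\chi_j$. For $m\in\ZZ_q$, the matrix $(f(a+b+m))_{a,b}$ maps $\chi_j$ to $\widehat f(j)\omega^{-jm}\chi_{-j}$.
\end{claim}

\section{Gram matrices and Hadamard products}\label{sect:gram}

In this section, we show that a large admissible matrix is close to $J$ after a change of phases, and we attach a weighted graph to it. Let $G$ be an $n\times n$ admissible matrix of rank at most $r$, where $n$ is sufficiently large, and let $\mu_1\geq\dots\geq\mu_n\geq0$ be its eigenvalues. We begin with a crude estimate.

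\begin{lemma}\label{lemma:crude}
$\mu_2\leq c(\lambda+1)$ and $\mu_1=n+O(1)$.
\end{lemma}

\begin{proof}
Let $w$ be the first column of $G$, and let $D=\diag(w)$. The Cauchy--Schwarz inequality for the form given by $G$ shows that $G\succeq ww^*/(\lambda+1)$. By (\ref{equ:identity}) and Lemma \ref{lemma:schur},
$$cI+J=G\circ\overline G\succeq\frac{G\circ(\overline ww^T)}{\lambda+1}=\frac{D^*GD}{\lambda+1}.$$
Every entry of $w$ has absolute value at least $1$. Therefore, if $y\perp\one$, then
$$(Dy)^*G(Dy)\leq c(\lambda+1)\|y\|_2^2\leq c(\lambda+1)\|Dy\|_2^2.$$
These vectors $Dy$ form a hyperplane, so $\mu_2\leq c(\lambda+1)$ by the min-max principle.

Each diagonal entry of $G^2$ equals $(\lambda+1)^2+n-1=n+c$, so $\sum_j\mu_j^2=n(n+c)$. As $\sum_{j\geq2}\mu_j^2\leq\mu_2\tr G=O(n)$, we get $\mu_1=n+O(1)$.
\end{proof}

After conjugating by a diagonal unitary matrix, we may assume that $\mu_1$ has an eigenvector $g$ with nonnegative real entries. Normalize it so that $\|g\|_2^2=\mu_1$, and write
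$$G=gg^T+K.$$
Then $K\succeq0$, $Kg=0$, $\rank K\leq r-1$ and $\|K\|=\mu_2$. The diagonal of $G^2=\mu_1gg^T+K^2$ gives
\begin{equation}\label{equ:diag}
n+c=\mu_1g(u)^2+(K^2)_{u,u}\qquad\mbox{for every }u\in[n].
\end{equation}

\begin{claim}\label{claim:flat}
For every $u\in [n]$, we have $g(u)=1+O(1/n)$ and $K_{u,u}=\lambda+O(1/n)$.
\end{claim}

\begin{proof}
By Lemma \ref{lemma:crude}, $0\leq(K^2)_{u,u}\leq\mu_2^2=O(1)$ and $\mu_1=n+O(1)$. Now use (\ref{equ:diag}) and $K_{u,u}=\lambda+1-g(u)^2$.
\end{proof}

Knowing that $g$ is almost constant, we take a second Hadamard product to get sharp estimates.

\begin{lemma}\label{lemma:sharp}
Let $\gamma=\max_ug(u)^{-2}$. Then
$$\|K\|\leq c+O(1/n)\qquad\mbox{and}\qquad\tr K\leq c\gamma(r-1)+O(1/n).$$
Moreover, $(K^2)_{u,u}\leq c\lambda+O(1/n)$ for every $u\in[n]$.
\end{lemma}

\begin{proof}
This time let $D=\diag(g)$. As $G\succeq K$ and $\overline G\succeq gg^T$, Lemma \ref{lemma:schur} gives
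$$cI+J\succeq K\circ(gg^T)=DKD.$$
Hence, $K\preceq c\gamma I+zz^T$, where $z=D^{-1}\one$. Let $\Pi$ be the orthogonal projection onto the range of $K$. Then
$$K=\Pi K\Pi\preceq c\gamma\Pi+(\Pi z)(\Pi z)^*.$$
Since $\Pi g=0$, Claim \ref{claim:flat} gives $\|\Pi z\|_2^2\leq\|z-g\|_2^2=O(1/n)$. Also, $\gamma=1+O(1/n)$. Taking norms and traces proves the first two inequalities. The last one follows from $K^2\preceq\|K\|\cdot K$ and Claim \ref{claim:flat}.
\end{proof}

Since $\tr K=\lambda n+O(1)$, the trace bound already implies (\ref{equ:balla}). To go further, define the real symmetric matrix $W$ by $W_{u,u}=0$ and
$$W_{u,v}=|G_{u,v}-1|^2=2-2\re G_{u,v}\qquad\mbox{for }u\neq v.$$
Then
\begin{equation}\label{equ:real}
\lambda I+J-\tfrac12W=\re G=gg^T+\re K,
\end{equation}
and the right hand side shows that
\begin{equation}\label{equ:rank}
\rank(\re G)\leq1+2(r-1)=2r-1.
\end{equation}

\begin{lemma}\label{lemma:W}
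The matrix $W$ has the following properties.
\begin{itemize}
\item[1.] Its entries are nonnegative, and at most $\min\{4,\lambda^2+O(1/n)\}$.
\item[2.] Its row sums are at most $\lambda^2(\lambda+1)+O(n^{-1/2})$.
\item[3.] $x^TWx\leq2\lambda\|x\|_2^2+O(1/n)\|x\|_1^2$ for every $x\in\RR^n$.
\item[4.] The kernel of $2\lambda I-W$ has dimension at least $n-2r$.
\end{itemize}
\end{lemma}

\begin{proof}
By Claim \ref{claim:flat}, all entries of $gg^T-J$ are $O(1/n)$. Thus $G_{u,v}-1=K_{u,v}+O(1/n)$. Part 1 follows, as for $u\neq v$ we have $|G_{u,v}|=1$ and $|K_{u,v}|^2\leq K_{u,u}K_{v,v}=\lambda^2+O(1/n)$.

For part 2, Lemma \ref{lemma:sharp} gives
$$\sum_{v\neq u}|K_{u,v}|^2=(K^2)_{u,u}-K_{u,u}^2\leq c\lambda-\lambda^2+O(1/n)=\lambda^2(\lambda+1)+O(1/n).$$
Changing each entry of a row by $O(1/n)$ changes its Euclidean norm by $O(n^{-1/2})$, which gives the stated bound.

By (\ref{equ:real}), we have $2\lambda I-W=2\re K+2(gg^T-J)$. As $\re K\succeq0$, part 3 follows. Finally, $2\lambda I-W=2\re G-2J$ has rank at most $2r$ by (\ref{equ:rank}), proving part 4.
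\end{proof}

\section{Equiangular lines in the small angle regime}\label{sect:small}

In this section, we prove Theorem \ref{thm:exact}. Note that $\alpha>1/2$ is equivalent to $\lambda<1$. We first give the construction for this range.

\begin{lemma}\label{lemma:brouwer}
If $\lambda<1$ and $r$ is sufficiently large, then $\NC_\alpha(r)\geq2r-1$.
\end{lemma}

\begin{proof}
Let $n=2r-1$. Choose $\varepsilon(1),\dots,\varepsilon(r-1)\in\{-1,1\}$ uniformly and independently, and extend $\varepsilon$ to an odd function on $\ZZ_n$. The real odd function
$$s(a)=-\frac1n\sum_{j\in\ZZ_n}\varepsilon(j)\sin\frac{2\pi ja}{n}$$
satisfies $i\widehat s(j)=\varepsilon(j)$. Each $s(a)$ is a sum of $r-1$ independent terms with mean zero and absolute value at most $2/n$. By Hoeffding's inequality, $|s(a)|>n^{-1/4}$ has probability at most $2e^{-\sqrt n/4}$. Hence, we can fix $\varepsilon$ so that $\|s\|_\infty\leq n^{-1/4}$.

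Let $\mathcal T$ be the compact convex set of odd functions $t:\ZZ_n\to\RR$ with $\|t\|_2\leq\sqrt\lambda$ and $\|t\|_\infty\leq2n^{-1/4}$. For $t\in\mathcal T$, put $w_t(a)=1-\sqrt{1-t(a)^2}$. This function is even and $0\leq w_t\leq t^2$, so
$$\|w_t\|_1\leq\lambda\qquad\mbox{and}\qquad\|w_t\|_2\leq\|t\|_\infty\|t\|_2\leq2n^{-1/4}.$$
Let $\delta_0$ be the indicator function of $0$, and define $F(t)=s*(\lambda\delta_0-w_t)$. Then $F(t)$ is real and odd, and $\|F(t)\|_\infty\leq2\lambda\|s\|_\infty\leq2n^{-1/4}$. As $|\widehat s|\leq1$, Parseval's identity gives
$$\|F(t)\|_2\leq\lambda+2n^{-1/4}\leq\sqrt\lambda$$
for large $n$. Thus $F$ maps $\mathcal T$ continuously to itself, and by Brouwer's theorem it has a fixed point $t$.

Set $f=\lambda\delta_0+1-w_t+it$, and $G=(f(b-a))_{a,b}$. We have $f(0)=\lambda+1$, $f(-a)=\overline{f(a)}$, and $|f(a)|=1$ for $a\neq0$. By Claim \ref{claim:circulant}, the eigenvalues of $G$ are $\widehat f(0)=\lambda+n-\|w_t\|_1>0$ and
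$$\widehat f(j)=\lambda-\widehat{w_t}(j)+i\,\widehat t(j)=(1+\varepsilon(j))(\lambda-\widehat{w_t}(j))\qquad(j\neq0),$$
where the second equality uses $t=F(t)$. These are nonnegative because $|\widehat{w_t}(j)|\leq\|w_t\|_1\leq\lambda$, and at least $r-1$ of them vanish. So $G$ is admissible and has rank at most $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
Let $n=\NC_\alpha(r)\geq r$, let $G$ be an $n\times n$ admissible matrix of rank at most $r$, and use the notation of Section \ref{sect:gram}.

\begin{description}
\item[Case 1.] $\lambda<1$.

We have $\lambda^2(\lambda+1)<2\lambda$. The norm of a nonnegative symmetric matrix is at most its largest row sum, so $\|W\|<2\lambda$ by Lemma \ref{lemma:W}. Hence, $\re G$ is positive definite by (\ref{equ:real}), and (\ref{equ:rank}) gives $n\leq2r-1$. Lemma \ref{lemma:brouwer} gives the reverse inequality.

\item[Case 2.] $\lambda=1$, so $c=3$.

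Let $Y=(e^{2\pi i(b-a)/3})_{a,b\in\ZZ_3}$. This matrix is positive semidefinite of rank $1$, and $|1+Y_{a,b}|=1$ for $a\neq b$. Thus $I_{r-1}\otimes Y+J$ is admissible of rank at most $r$, and $n\geq3r-3$.

For the upper bound, note that $\tr K=2n-\mu_1=n+O(1)$. Since $\rank K\leq r-1\leq n/3$, the Cauchy--Schwarz inequality gives $\tr K^2\geq3(\tr K)^2/n\geq3n-O(1)$. Therefore,
$$\mu_1^2=n(n+3)-\tr K^2\leq n^2+O(1),$$
that is, $\mu_1\leq n+O(1/n)$. By (\ref{equ:diag}) and Lemma \ref{lemma:sharp}, we also have $\mu_1g(u)^2\geq n-O(1/n)$ for every $u$. It follows that $\gamma\leq1+O(1/n^2)$. Using Lemma \ref{lemma:sharp} again,
$$n-O(1/n)\leq2n-\mu_1=\tr K\leq3(r-1)+O(1/n).$$
As $n$ is a large integer, $n\leq3r-3$.\qedhere
\end{description}
\end{proof}

\section{Eigenvalue multiplicity in weighted graphs}\label{sect:mult}

In this section, we prove Theorem \ref{thm:mult}. Let $W$ be as in that theorem, and let $n$ be large. Implied constants may depend on $k,\theta,w_0,C$.

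\medskip
\noindent
\textbf{Proof outline.} Condition (\ref{equ:local}) says that $\theta$ behaves like the largest eigenvalue of $W$ on vectors of small support. From this we derive an approximate form of the Perron--Frobenius theorem: if a unit eigenvector for $\theta$ vanishes at a vertex, then it is small at all vertices joined to it by a short path of heavy edges. Imposing at most $n/k$ zeros then controls all components of heavy edges with at least $k$ vertices. The other components have spectral radius bounded away from $\theta$, so they carry little of the eigenspace.

\begin{lemma}\label{lemma:harnack}
Let $f\in\RR^n$ be a unit vector with $Wf=\theta f$. Then for all $u,v\in[n]$,
$$W_{u,v}|f(v)|\leq\theta|f(u)|+O\left((\log n)^{-1/2}\right).$$
\end{lemma}

\begin{proof}
Let $\phi(u)=|f(u)|$, and for $t>0$ let $\psi_t(u)=\max\{\phi(u)-t,0\}$. We have
$$\int_0^\infty\|\psi_t\|_1\,dt=\frac12\qquad\mbox{and}\qquad\int_{n^{-1/4}}^{n^{-1/8}}\frac{dt}{t}=\frac{\log n}{8}.$$
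Hence, some $t\in[n^{-1/4},n^{-1/8}]$ satisfies $t\|\psi_t\|_1\leq4/\log n$. Fix this $t$, and write $\psi=\psi_t$. In particular, $\|\psi\|_1\leq n^{1/4}$.

As $W$ is nonnegative, we have $W\phi\geq\theta\phi\geq\theta\psi$ coordinatewise. The bound on the row sums gives $W\psi\geq W\phi-Ct\one$. Therefore,
\begin{equation}\label{equ:almost}
\psi^T(\theta I-W)\psi\leq Ct\|\psi\|_1\leq\frac{4C}{\log n}.
\end{equation}
Let $s=(\log n)^{-1/2}$, and apply (\ref{equ:local}) to $x=\psi+se_u$, where $e_u$ is the standard basis vector. Since $W_{u,u}=0$ and $\|x\|_1^2=O(n^{1/2})$, we get
$$0\leq\psi^T(\theta I-W)\psi+2s\big(\theta\psi(u)-(W\psi)(u)\big)+\theta s^2+O(n^{-1/2}).$$
By (\ref{equ:almost}), this implies $(W\psi)(u)\leq\theta\psi(u)+O(s)$. Thus
$$W_{u,v}\phi(v)\leq(W\phi)(u)\leq(W\psi)(u)+Ct\leq\theta\phi(u)+O(s),$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
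Let $\eta=(\log n)^{-1/(4k-3)}$, and let $\Gamma$ be the graph on $[n]$ in which $uv$ is an edge if $W_{u,v}\geq\eta$. Let $A$ be the union of the components of $\Gamma$ with fewer than $k$ vertices. Choose a maximal set $S\subset[n]\setminus A$ whose elements have pairwise distance at least $2k-1$ in $\Gamma$. The balls of radius $k-1$ around the elements of $S$ are disjoint, and each has at least $k$ vertices, so $|S|\leq n/k$.

Let $E$ be the space of all $f\in\RR^n$ that satisfy $Wf=\theta f$ and vanish on $S$. The multiplicity of $\theta$ is at most $\dim E+n/k$, so it suffices to show that $\dim E=O(\eta n)$. Let $P$ be the orthogonal projection onto $E$. Then $\dim E=\sum_vP_{v,v}$, and we split this sum into two parts.

First, let $v\notin A$. By the maximality of $S$, there is a path of length at most $2k-2$ from $S$ to $v$ in $\Gamma$. Applying Lemma \ref{lemma:harnack} to its edges in turn, every unit vector $f\in E$ satisfies
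$$|f(v)|=O\left(\eta^{-(2k-2)}(\log n)^{-1/2}\right)=O(\eta^{1/2}).$$
If $P_{v,v}\neq0$, then $f=Pe_v/\sqrt{P_{v,v}}$ is such a vector, and $f(v)^2=P_{v,v}$. Hence, $\sum_{v\notin A}P_{v,v}=O(\eta n)$.

Now write $W=W'+W''$, where $W'$ keeps the entries that are at least $\eta$. Then $\|W''\|_F^2\leq\eta\sum_{u,v}W_{u,v}\leq C\eta n$. Let $\delta=\theta-(k-2)w_0>0$. Each vertex of $A$ has at most $k-2$ neighbours in $\Gamma$, so the principal submatrix $W'[A]$ has norm at most $\theta-\delta$. No edge of $\Gamma$ leaves $A$, so every $f\in E$ satisfies
$$(\theta I-W'[A])\,f|_A=(W''f)|_A.$$
This gives $\delta\|f|_A\|_2\leq\|W''f\|_2$. Squaring and summing over an orthonormal basis of $E$, we conclude that
$$\sum_{v\in A}P_{v,v}\leq\delta^{-2}\|W''\|_F^2=O(\eta n).$$
Together with the first part, this proves the theorem.
\end{proof}

\section{Equiangular lines in the large angle regime}\label{sect:large}

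In this section, we treat $\alpha<1/2$, that is, $\lambda>1$. Set
\begin{equation}\label{equ:k}
k=\begin{cases}3&\mbox{if }1<\lambda<2,\\ \lceil\lambda/2\rceil+1&\mbox{if }\lambda\geq2.\end{cases}
\end{equation}
As $\frac{1+\alpha}{2\alpha}=\frac\lambda2+1$, our goal is to show that $\NC_\alpha(r)=(\frac{2k}{k-1}+o(1))r$. We first build a single block. All Fourier transforms in this section are over $\ZZ_k$.

\begin{lemma}\label{lemma:block}
There is a function $y:\ZZ_k\to\CC$ such that
\begin{itemize}
\item[1.] $y(0)=\lambda$, $y(-a)=\overline{y(a)}$, and $|1+y(a)|=1$ for $a\neq0$,
\item[2.] $\widehat y(0)=0$, and $\widehat y(j)>0$ for $j\neq0$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\lambda=2$, then $k=2$, and we take $y(0)=2$, $y(1)=-2$. Otherwise, $k\geq3$ and $2k-6\leq\lambda\leq2k-2$, so $\lambda=2k-4-2\cos\varphi$ for some real $\varphi$. Let $y(0)=\lambda$, let $y(\pm1)=e^{\pm i\varphi}-1$, and let $y(a)=-2$ for all other $a$. Part 1 is clear, and $\widehat y(0)=\lambda+2\cos\varphi-2-2(k-3)=0$. For $j\neq0$,
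$$\widehat y(j)=\lambda+2+2\re\big((1+e^{i\varphi})\omega^j\big)\geq\lambda-2,$$
which settles the case $\lambda>2$. If $1<\lambda<2$, then $k=3$ and $\lambda=2-2\cos\varphi$, so
$$\widehat y(\pm1)=3-3\cos\varphi\mp\sqrt3\sin\varphi.$$
These two numbers have sum $3\lambda$ and product $3\lambda(\lambda-1)$, so both are positive.
\end{proof}

Next, we join $h^2$ copies of this block. Recall that a \emph{Hadamard matrix} is a square matrix with entries $\pm1$ and pairwise orthogonal rows.

\begin{lemma}\label{lemma:construction}
Let $h$ be sufficiently large, and suppose that there is a Hadamard matrix of order $h$. Then there is an admissible matrix of size $kh^2$ and rank at most $(k-1)\binom h2+kh$.
\end{lemma}

\begin{proof}
Let $y$ be given by Lemma \ref{lemma:block}, and write $Y=(y(b-a))_{a,b}$ and $\kappa_j=\widehat y(j)$. Define $\beta:\ZZ_k\to\RR$ by
$$\widehat\beta(j)=\sqrt{\kappa_j\kappa_{-j}}.$$
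This function is real because its transform is real and even. Let $\rho(a)=\sqrt{1-\beta(a)^2/h^2}$. As $\rho(a)=1-O(h^{-2})$, we have
\begin{equation}\label{equ:rho}
0\leq\widehat\rho(0)\leq k\qquad\mbox{and}\qquad\widehat\rho(j)=O(h^{-2})\quad\mbox{for }j\neq0.
\end{equation}
We assign a shift $m_{st}=m_{ts}\in\ZZ_k$ to each pair of distinct $s,t\in[h]$. For $j\neq0$, let $\Omega_j$ be the $h\times h$ matrix with zero diagonal and with $(s,t)$ entry $\omega^{-jm_{st}}$ for $s\neq t$.

\begin{claim}\label{claim:shifts}
The shifts can be chosen so that $\|\Omega_j\|=O(h^{3/4})$ for every $j\neq0$.
\end{claim}

\begin{proof}
Choose them uniformly and independently. Writing $\Omega=\Omega_j$, we have
$$\|\Omega\|^4\leq\tr\big((\Omega\Omega^*)^2\big)=\sum_{s,t,u,v}\Omega_{s,t}\overline{\Omega_{u,t}}\,\Omega_{u,v}\overline{\Omega_{s,v}}.$$
A nonzero term with $s\neq u$ and $t\neq v$ is a product of four independent variables of mean zero. At most $2h^3$ other terms remain. Hence, the expectation of $\sum_{j\neq0}\|\Omega_j\|^4$ is at most $2kh^3$.
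\end{proof}

Fix such shifts, and define the real symmetric $k\times k$ matrices
$$B_{st}=\big(\beta(a+b+m_{st})\big)_{a,b}\qquad\mbox{and}\qquad R_{st}=\big(\rho(a+b+m_{st})\big)_{a,b}.$$
By changing the signs of columns, we may assume that one row of the Hadamard matrix is $\one$. For each $s\in[h]$, list its rows as column vectors $x_{s1},\dots,x_{sh}$, in such a way that $x_{ss}=\one$. Let $G$ be the $h\times h$ block matrix whose blocks, each of size $hk$, are
\begin{align*}
G_{ss}&=I_h\otimes Y+J_h\otimes J_k,\\
G_{st}&=J_h\otimes R_{st}+\frac ih\,(x_{st}x_{ts}^T)\otimes B_{st}\qquad\mbox{for }s<t,
\end{align*}
and $G_{ts}=G_{st}^*$. The diagonal entries of $G$ are $\lambda+1$. Every other entry is equal to $1$, or to $1+y(a)$ with $a\neq0$, or to $\rho(a)\pm i\beta(a)/h$ for some $a$. All these numbers have absolute value $1$. It remains to show that $G\succeq0$, and to bound its rank.

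The space $\CC^h\otimes\CC^h\otimes\CC^k$ is the orthogonal sum of the $h^2$ subspaces
$$V_{st}=\{e_s\otimes h^{-1/2}x_{st}\otimes z:z\in\CC^k\},$$
each of which we identify with $\CC^k$. The vectors $x_{s1},\dots,x_{sh}$ are pairwise orthogonal, and in particular $J_hx_{st}=0$ for $t\neq s$. It follows that $G$ preserves $V_{st}\oplus V_{ts}$ for all $s<t$, and also $V_0=\bigoplus_sV_{ss}$. We examine these subspaces separately.

On $V_{st}\oplus V_{ts}$, the matrix $G$ acts as
$$\begin{pmatrix}Y&iB_{st}\\-iB_{st}&Y\end{pmatrix}.$$
By Claim \ref{claim:circulant}, for each $j\in\ZZ_k$ this preserves the span of $(\chi_{-j},0)$ and $(0,\chi_j)$, on which it acts as
$$\begin{pmatrix}\kappa_{-j}&i\omega^{-jm_{st}}\sqrt{\kappa_j\kappa_{-j}}\\-i\omega^{jm_{st}}\sqrt{\kappa_j\kappa_{-j}}&\kappa_j\end{pmatrix}.$$
This matrix is zero if $j=0$, and is positive semidefinite of rank $1$ otherwise. So $G$ is positive semidefinite of rank $k-1$ on $V_{st}\oplus V_{ts}$.

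On $V_0\cong\CC^h\otimes\CC^k$, the matrix $G$ acts as the block matrix $Q$ with $Q_{ss}=Y+hJ_k$ and $Q_{st}=hR_{st}$ for $s\neq t$. By Claim \ref{claim:circulant}, $Q$ preserves $\CC^h\otimes\chi_0$, and acts on it as
$$h\big(k-\widehat\rho(0)\big)I_h+h\widehat\rho(0)J_h,$$
which is positive semidefinite by (\ref{equ:rho}). On the orthogonal complement, $Q$ acts as
$$I_h\otimes Y+\sum_{j\neq0}h\widehat\rho(j)\,\Omega_j\otimes(\chi_{-j}\chi_j^*).$$
Here, the first term has smallest eigenvalue $\min_{j\neq0}\kappa_j$, a positive number independent of $h$. The sum has norm $O(h\cdot h^{-2}\cdot h^{3/4})=O(h^{-1/4})$ by (\ref{equ:rho}) and Claim \ref{claim:shifts}. Thus $Q\succeq0$ for large $h$.

We conclude that $G$ is admissible. Since $\dim V_0=kh$, its rank is at most $(k-1)\binom h2+kh$.
\end{proof}

We now have all the ingredients of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
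The case $\alpha\geq1/2$ follows from Theorem \ref{thm:exact}, so let $\lambda>1$, and let $k$ be as in (\ref{equ:k}).

We start with the lower bound. Paley \cite{Paley} constructed a Hadamard matrix of order $p+1$ for every prime $p\equiv3\pmod4$. Let $h$ be the largest number of this form with $(k-1)\binom h2+kh\leq r$. By the prime number theorem for arithmetic progressions, the ratio of consecutive such primes tends to $1$, so $h^2=(2+o(1))r/(k-1)$. Lemma \ref{lemma:construction} gives
$$\NC_\alpha(r)\geq kh^2=\left(\frac{2k}{k-1}+o(1)\right)r.$$

For the upper bound, let $n=\NC_\alpha(r)\geq r$, and let $W$ be the matrix of Section \ref{sect:gram} for an admissible matrix of size $n$ and rank at most $r$. Set $\theta=2\lambda$. If $\lambda\geq2$, let $w_0=4$. If $1<\lambda<2$, let $w_0$ be any fixed number in $(\lambda^2,2\lambda)$. In both cases $(k-2)w_0<\theta$. By parts 1--3 of Lemma \ref{lemma:W}, the hypotheses of Theorem \ref{thm:mult} hold for large $n$, with $C$ depending only on $\alpha$. Combining that theorem with part 4 of the lemma, we get
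$$n-2r\leq\frac nk+o(n).$$
Hence, $n\leq(\frac{2k}{k-1}+o(1))r$.
\end{proof}

\section{Concluding remarks}

For $\alpha<1/2$, we have determined the leading term of $\NC_\alpha(r)$, but not its exact value. With $k$ as in (\ref{equ:k}), our upper bound exceeds $\frac{2k}{k-1}r$ by $O(r/(\log r)^{1/(4k-3)})$. In the dimensions provided by Lemma \ref{lemma:construction}, our lower bound falls short of it by $O(\sqrt r)$. In view of Theorem \ref{thm:exact}, we ask the following.

\begin{problem}
Let $\alpha<1/2$. Is it true that $\NC_\alpha(r)=\frac{2k}{k-1}r+O_\alpha(1)$?
\end{problem}

The first case to consider may be $\alpha=1/3$. There, Lemma \ref{lemma:sharp} gives $\NC_{1/3}(r)\leq4r+O(1)$, so a positive answer only requires a better construction.

We have made no attempt to optimize how large $r$ must be in terms of $\alpha$. In the real case, the range in which $r$ is polynomial in $1/\alpha$ is studied in \cite{Balla,BB}. Our limit tends to $2$ as $\alpha\to0$, which suggests a corresponding question over $\CC$.

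\begin{problem}
How fast must $r$ grow as $\alpha\to0$ to guarantee that $\NC_\alpha(r)=(2+o(1))r$?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Balla}
I. Balla.
``Equiangular lines via matrix projection.''
arXiv:2110.15842 (2021).

\bibitem{BB}
I. Balla and M. Buci\'c.
``Equiangular lines via improved eigenvalue multiplicity.''
arXiv:2409.16219 (2024).

\bibitem{BDKS}
I. Balla, F. Dr\"axler, P. Keevash, and B. Sudakov.
``Equiangular lines and spherical codes in Euclidean space.''
Invent. Math. 211 (2018): 179--212.

\bibitem{Bukh}
B. Bukh.
``Bounds on equiangular lines and on related spherical codes.''
SIAM J. Discrete Math. 30 (2016): 549--554.

\bibitem{DGS}
P. Delsarte, J. M. Goethals, and J. J. Seidel.
``Bounds for systems of lines, and Jacobi polynomials.''
Philips Research Reports 30 (1975): 91--105.

\bibitem{FMT}
M. Fickus, D. G. Mixon, and J. C. Tremain.
``Steiner equiangular tight frames.''
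Linear Algebra Appl. 436 (2012): 1014--1027.

\bibitem{GS70}
J. M. Goethals and J. J. Seidel.
``Strongly regular graphs derived from combinatorial designs.''
Canad. J. Math. 22 (1970): 597--614.

\bibitem{Ihringer}
F. Ihringer.
``Approximately strongly regular graphs.''
Discrete Math. 346 (2023): 113299.

\bibitem{JP}
Z. Jiang and A. Polyanskii.
``Forbidden subgraphs for graphs of bounded spectral radius, with applications to equiangular lines.''
Israel J. Math. 236 (2020): 393--421.

\bibitem{JTYZZ}
Z. Jiang, J. Tidor, Y. Yao, S. Zhang, and Y. Zhao.
``Equiangular lines with a fixed angle.''
Ann. of Math. 194 (2021): 729--743.

\bibitem{JMTZ}
Z. Jin, A. Milojevi\'c, I. Tomon, and S. Zhang.
``From small eigenvalues to large cuts, and Chowla's cosine problem.''
arXiv:2509.03490 (2025).

\bibitem{LS73}
P. W. H. Lemmens and J. J. Seidel.
``Equiangular lines.''
J. Algebra 24 (1973): 494--512.

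\bibitem{Neumaier}
A. Neumaier.
``Graph representations, two-distance sets, and equiangular lines.''
Linear Algebra Appl. 114/115 (1989): 141--156.

\bibitem{Paley}
R. E. A. C. Paley.
``On orthogonal matrices.''
J. Math. and Phys. 12 (1933): 311--320.

\bibitem{RST}
E. R\"aty, B. Sudakov, and I. Tomon.
``Positive discrepancy, MaxCut, and eigenvalues of graphs.''
arXiv:2311.02070 (2023).

\bibitem{Renes}
J. M. Renes.
``Equiangular tight frames from Paley tournaments.''
Linear Algebra Appl. 426 (2007): 497--501.

\bibitem{Zauner}
G. Zauner.
``Quantendesigns: Grundz\"uge einer nichtkommutativen Designtheorie.''
PhD thesis, University of Vienna (1999).

\end{thebibliography}
\end{document}
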